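\documentclass[11pt, leqno]{amsart}
\usepackage{amsthm, amsmath, amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Q}{{\bf Q}}
\newcommand{\Z}{{\bf Z}}
\newcommand{\Fp}{{\bf F}_p}
\newcommand{\T}{{\bf T}}
\newcommand{\Ad}{{\bf A}}
\renewcommand{\O}{{\mathcal O}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\JJ}{{\mathcal J}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\q}{{\mathfrak q}}
\newcommand{\PP}{{\mathfrak P}}
\newcommand{\hh}{{\sf h}}
\newcommand{\Cl}{{\rm Cl}}
\newcommand{\Det}{{\rm Det}}
\newcommand{\SK}{{\rm SK}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\inv}{{\rm inv}}
\newcommand{\ob}{{\rm ob}}
\newcommand{\ab}{{\rm ab}}

\begin{document}

\title[Realizable classes for solvable groups]{Realizable Galois module classes\\ for solvable groups}
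\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent {\bf Abstract:}
{\sl For every number field $F$ and every finite solvable group $G$ we determine the classes in $\Cl(\O_F[G])$ which come from rings of integers of tame $G$-extensions of $F$. In particular we prove that they form a subgroup. McCulloh's conjectural formula for these classes holds up to a correction, which for a $p$-group is controlled by $\SK_1(\Z_p[G])$. We show by an example that the correction is necessary.}

\bigskip

\centerline{\sc Contents}
\medskip

\noindent \S 1. Introduction\\
\S 2. Generalities\\
\S 3. The linear obstruction and cyclic decomposition groups\\
\S 4. The higher obstructions\\
\S 5. Determinants of resolvents and realizable classes\\
\S 6. A counterexample to McCulloh's formula

\section{Introduction}

Let $F$ be a number field with ring of integers $\O_F$, and let $G$ be a finite group. If $L/F$ is a tamely ramified Galois algebra with group $G$, then $\O_L$ is a locally free $\O_F[G]$-module and has a class $[\O_L]$ in the locally free class group $\Cl(\O_F[G])$. The classes which arise in this way are called \emph{realizable}. We write $R(\O_F[G])$ for the set of them.

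The structure of $\O_L$ over $\Z[G]$ is the subject of Fr\"ohlich's conjecture. Taylor proved that conjecture [T] by means of the group logarithm and the fixed point theorem for determinants of $p$-adic group rings, the tools which Chinburg, Pappas and Taylor develop further in [CPT1] and [CPT2]. The structure over $\O_F[G]$ is finer, and the basic problem about it is to determine $R(\O_F[G])$. In this paper we solve that problem for solvable groups.

For abelian $G$ the answer is due to McCulloh [Mc], and his formula makes sense for any $G$. Using determinants of resolvents, one embeds $\Cl(\O_F[G])$ in a profinite group $\CC$. One then defines a homomorphism $\Theta:\JJ\to\CC$, where $\JJ$ is a group which records Frobenius elements and ramification divisors (see \S\ref{s5}). Put
\[
M(\O_F[G])=\Cl(\O_F[G])\cap\Theta(\JJ).
\]
McCulloh's theorem states that $R(\O_F[G])=M(\O_F[G])$ when $G$ is abelian. For general $G$ he showed that $R(\O_F[G])\subset M(\O_F[G])$ and conjectured equality; see [AM]. The weaker conjecture that $R(\O_F[G])$ is a subgroup, and its analogues for maximal orders and for Steinitz classes, have been verified for particular families of groups, for instance in [BS], [BGS] and [Co]. The most general result known to us is that of Agboola and McCulloh [AM]. It treats groups of odd order, under hypotheses on the roots of unity and the class number of $F$.

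\begin{thm}\label{tA}
Let $F$ be any number field and $G$ a finite solvable group. Then $R(\O_F[G])$ is a subgroup of $\Cl(\O_F[G])$. Each of its elements is the class of $\O_L$ for a tame Galois \emph{field} extension $L/F$ with group $G$. One may take $L$ to be unramified at any given finite set of places and linearly disjoint from any given finite extension of $F$.
\end{thm}

Restriction and extension of scalars induce homomorphisms of class groups, so we obtain:

\begin{cor}
If $G$ is solvable, the Steinitz classes of the tame Galois extensions of $F$ with group $G$ form a subgroup of $\Cl(\O_F)$. The same holds for the realizable classes over a maximal order containing $\O_F[G]$.
\end{cor}

We can say what the subgroup is. Let $\mu_F$ be the group of roots of unity of $F$ and $w_F$ its order. Let $\BB\subset H^2(G,\mu_F)$ consist of the central extensions in which commuting elements of $G$ have commuting lifts. In \S\ref{s5} we define a residue homomorphism $\partial:\JJ\to\Hom(\BB,\Q/\Z)$. Let $\overline H_2(G)$ be the quotient of $H_2(G,\Z)$ by the images of the groups $H_2(A,\Z)$, for $A\subset G$ abelian.

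\begin{thm}\label{tB}
(a) For every finite group $G$ we have
\[
R(\O_F[G])\subset \Cl(\O_F[G])\cap\Theta(\ker\partial),
\]
and equality holds if $G$ is solvable.

(b) If $G$ is solvable, then $M(\O_F[G])/R(\O_F[G])$ is a subquotient of $\overline H_2(G)/w_F\overline H_2(G)$.
\end{thm}

Thus McCulloh's formula is true for solvable groups of order prime to $w_F$, and for solvable groups with abelian Sylow subgroups. For a $p$-group, Oliver [O, Ch.~8] has identified $\overline H_2(G)$ with $\SK_1(\Z_p[G])$, so the formula is also true when this group vanishes. In general it is false.

\begin{thm}\label{tC}
There are a group $G$ of order $2^9$ and an abelian number field $F$ such that $R(\O_F[G])\neq M(\O_F[G])$.
\end{thm}

For non-solvable groups we prove only the inclusion in Theorem \ref{tB}(a).

The class $[\O_L]$ is a sum of local terms over \emph{all} primes. So it is not enough to prescribe $L$ at finitely many places: one must also control the primes which become ramified in the course of the construction. Our main tool, Theorem \ref{tE}, provides this control. It says that an embedding problem with solvable kernel can be solved with prescribed local behaviour as soon as a reciprocity obstruction vanishes, and that all further ramified primes can be made to split completely in a given field. We prove it one abelian layer at a time, keeping the obstruction for the remaining layers equal to zero. That obstruction has linear, quadratic and cubic parts, and we remove them in turn.

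Several ideas in the proof come from elsewhere. The use of primes with cyclic decomposition groups goes back to Scholz and Reichardt. The pigeonhole argument in \S\ref{3.4} adapts that of Shafarevich, as presented in [NSW, Ch.~IX]. Without the control of the ramified primes, results of this kind were proved by Harpaz and Wittenberg [HW] for supersolvable groups, and have been announced by Demeio [D] for solvable groups. Demeio also studies triple differences of the obstruction, following an idea of Smith [Sm]. Residues like our $\partial$ occur in the work of Loughran and Santens [LS] on Malle's conjecture. We do not use the results of [HW], [D], [Sm] or [LS].

The paper is organized as follows. Section \ref{s2} defines the obstruction and states Theorem \ref{tE}, which is proved in Sections \ref{s3} and \ref{s4}. Section \ref{s5} combines it with the fixed point theorem for determinants to prove Theorems \ref{tA} and \ref{tB}. Section \ref{s6} proves Theorem \ref{tC}.

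\section{Generalities}\label{s2}

\subsection{Local invariants}

Let $F^c$ be an algebraic closure of $F$ and put $\Omega=\Gal(F^c/F)$. For each place $v$ choose a decomposition group $\Omega_v$. Fix a finite non-empty set of prime numbers, containing the prime divisors of the orders of all the finite kernels which occur below. Let $\mu\subset F^{c\times}$ be the group of roots of unity whose orders involve only these primes. We write $\mu$ additively and fix an embedding of abstract groups $\mu\subset\Q/\Z$. For a finite module $A$ we put $A'=\Hom(A,\mu)$, and a star denotes the Pontryagin dual. Cochains are continuous, inhomogeneous and normalized.

Let $c\in Z^3(\Omega,\mu)$. Suppose we are given $t_v\in C^2(\Omega_v,\mu)$ with $dt_v=c|_{\Omega_v}$, unramified for almost all $v$. Since $H^3(\Omega,\mu)=0$ ([Ta, \S 11.4]), we can write $c=de$. By the reciprocity law for the Brauer group,
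\[
I(c,t)=\sum\nolimits_v\inv_v\,(t_v-e|_{\Omega_v})\in\Q/\Z
\]
does not depend on $e$. At a prime where $c$ and $\mu$ are unramified, an unramified $t_v$ exists and is unique up to coboundaries. We use it wherever no other $t_v$ is specified.

If an element $a$ of a group acts trivially on $\mu$, we have the usual homotopy for conjugation by $a$:
\[
(\hh_af)(g_1,\dots,g_{k-1})=\sum_{i=0}^{k-1}(-1)^{i+1}f(ag_1a^{-1},\dots,ag_ia^{-1},a,g_{i+1},\dots,g_{k-1}).
\]
It is functorial, it vanishes for $a=1$, and
\begin{equation}\label{homot}
{\rm ad}_a^*f-f=d\,\hh_af+\hh_a\,df .
\end{equation}

\subsection{Embedding problems}

Call a quotient $\rho:\Omega\to\Gamma$ \emph{admissible} if its field is a finite extension of $F(\mu)$. Such a group $\Gamma$ has arbitrarily small open normal subgroups which are procyclic and torsion free. Hence its cohomology groups with finite coefficients are finite.

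An \emph{embedding problem} is an extension $1\to N\to E\to\Gamma\to1$ with $\Gamma$ admissible and $N$ finite. \emph{Local data} for it are lifts $\pi_v:\Omega_v\to E$ of $\rho|_{\Omega_v}$, almost all unramified.

Let $V(E/\Gamma)$ be the group of pairs $(z,b)$ with $z\in Z^3(\Gamma,\mu)$, $b\in C^2(E,\mu)$ and $db=z$ on $E$, modulo the pairs $(df,f+dc)$ with $f\in C^2(\Gamma,\mu)$ and $c\in C^1(E,\mu)$. By the Hochschild--Serre spectral sequence it is built from subquotients of $H^1(\Gamma,\Hom(N,\mu))$ and $H^2(N,\mu)$, so it is finite. The \emph{obstruction} of the local data is the character
\[
\ob\in V(E/\Gamma)^*,\qquad \ob(z,b)=I\big(\rho^*z,(\pi_v^*b)_v\big).
\]
It does not change if an unramified $\pi_v$ is replaced by another unramified lift. By (\ref{homot}), it does not change if $\pi_v$ is conjugated by an element of $N$. If $E=N\rtimes\Gamma$, then $V(E/\Gamma)$ is the kernel of $H^2(E,\mu)\to H^2(\Gamma,\mu)$, and $\ob(\beta)=\sum_v\inv_v\,\pi_v^*\beta$.

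A \emph{level} is an open normal subgroup $U$ of $E$ with $U\cap N=1$. We identify it with its image in $\Gamma$. A prime $\q$ is \emph{$U$-split} if $\rho$ is unramified at $\q$ and $\rho(\Omega_\q)\subset U$. The inverse image of $U\subset \Gamma$ in $E$ is $N\times U$, so a lift of $\rho$ at such a prime is the same as a homomorphism $\phi:\Omega_\q\to N$. We call the lift \emph{cyclic} if $\phi$ has cyclic image.

\begin{thm}\label{tE}
Suppose that $N$ is solvable and that the local data $(\pi_v)$ have $\ob=0$. Let $U$ be a level. Let $S$ be a finite set of places containing the infinite places and those at which $\pi_v$ is ramified. Then $\rho$ has a surjective lift $\pi:\Omega\to E$ such that

(i) for $v\in S$, the restriction $\pi|_{\Omega_v}$ is conjugate to $\pi_v$ under $N$;

(ii) every prime outside $S$ which ramifies in $\pi$ is $U$-split, and $\pi$ is cyclic there.
\end{thm}

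\noindent{\bf Convention.} A level will always be chosen, or shrunk, after finitely many cochains have been fixed. We take it so small that these cochains factor through the quotient by $U$ and have values in $\mu^U$, and that $U$ fixes $\mu_n$, where $n=|N|^2$. If we use the fact that a cocycle becomes a coboundary on one of finitely many groups, a cobounding cochain is understood to be among those fixed.
\medskip

At a $U$-split prime, $\Hom(\Omega_\q,\Z/n)$ has a basis $\phi_1,\phi_2$ with $\phi_2$ unramified and $\inv_\q(\zeta\,\phi_1\cup\phi_2)=\zeta$ for $\zeta\in\mu_n$. For a $2$-cocycle $c$ and commuting elements $g,g'$ put $[g,g']_c=c(g,g')-c(g',g)$. When $A$ is abelian, this identifies $H^2(A,\mu)$ with $\Alt(A)=\Hom(\Lambda^2A,\mu)$. So if $c$ is one of the fixed cocycles on $N$, then
\begin{equation}\label{loc}
\inv_\q\,\phi^*c=[g,g']_c\quad\hbox{for }\phi=g^{\phi_1}g'^{\phi_2},\qquad \inv_\q\,\phi^*c=0\quad\hbox{for cyclic }\phi .
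\end{equation}

\subsection{Two algebraic facts}\label{2.3}

Let $P_1,\dots,P_k$ be finite modules for an admissible group $\Delta$. Call a cochain on $(P_1\times\dots\times P_k)\rtimes\Delta$ \emph{mixed} if it vanishes on each subgroup obtained by omitting one $P_i$. These subgroups are retracts, so the mixed cochains form a direct summand, compatibly with the Hochschild--Serre spectral sequence. By the K\"unneth formula, the mixed part of $H^j(\prod P_i,\mu)$ is zero for $j<k$ and is $\Hom(\bigotimes P_i,\mu)$ for $j=k$.

For a function $f$ on an abelian group, write $D_sf(x)=f(x+s)-f(x)$.

\begin{lemma}\label{fourier}
Let $X$ be a finite $\Fp$-vector space, $W$ a finite abelian group and $\Psi:X\to W^*$ a map. Let $k$ be $2$ or $3$. Suppose that for each non-zero $\beta\in W$ there are linear maps $j_1,\dots,j_k:\Fp^r\to X$ and an element $c\in\Q/\Z$ of order $p$ such that, identically on $X$,
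\[
D_{j_1s_1}\cdots D_{j_ks_k}\Psi(\,\cdot\,)(\beta)=c\sum\nolimits_{i=1}^r s_{1i}\cdots s_{ki}.
\]
If $|W|\,(3/4)^{r/8}<1$, then $\Psi$ is surjective.
\end{lemma}

Proof. Let $m_\beta$ be the mean of $\exp(2\pi i\,\Psi(x)(\beta))$ over $X$. Applying the Cauchy--Schwarz inequality $k$ times, we bound $|m_\beta|^{2^k}$ by the mean of $\exp(2\pi i\,c\sum s_{1i}\cdots s_{ki})$. That mean is $(1-(1-1/p)^{k-1})^r\le(3/4)^r$. Hence $\sum_{\beta\ne0}|m_\beta|<1$, and by Fourier inversion no fibre of $\Psi$ is empty.\ \ $\square$

\section{The linear obstruction and cyclic decomposition groups}\label{s3}

\subsection{The inductive step}

We keep the hypotheses of Theorem \ref{tE}. Let $N_1\subset N$ be normal in $E$, with $A=N/N_1$ a non-trivial elementary abelian $p$-group. Put $\bar E=E/N_1$ and $V=V(E/\bar E)$.

A \emph{configuration} is a lift $\bar\pi:\Omega\to\bar E$ of $\rho$, together with lifts $\pi_v':\Omega_v\to E$ of the $\bar\pi|_{\Omega_v}$, such that:
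\begin{itemize}
\item for $v\in S$, the lift $\pi'_v$ is conjugate to $\pi_v$ under $N$;
\item outside $S$, it is unramified except at finitely many $U$-split primes, where it is cyclic;
\item every subgroup of order $p$ in $A$ is the image of inertia at one of these primes.
\end{itemize}
The last condition makes $\bar\pi$ surjective. So $E\to\bar E$ is an embedding problem with local data $(\pi'_v)$, and a configuration has an obstruction in $V^*$.

\begin{prop}\label{step}
There is a configuration with trivial obstruction.
\end{prop}

Theorem \ref{tE} follows by induction on $|N|$: apply it to $E\to\bar E$, with the same $U$ and with the new ramified primes added to $S$. The proof of the proposition occupies this section and the next.

Choose a continuous section of $\bar E\to\Gamma$ preserving $1$, and let $\xi:\bar E\to A$ send $g$ to its left $A$-component. Then $d\xi=-\varepsilon$, where $\varepsilon\in Z^2(\Gamma,A)$ is the factor set. In a semidirect product, $\xi$ will denote the projection to the normal factor. The $3$-cocycles in the second step of the Hochschild--Serre filtration [HS] are those of the form
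\begin{equation}\label{lin}
z=\xi\cup\lambda+z_0,\qquad \lambda\in Z^2(\Gamma,A'),\quad z_0\in C^3(\Gamma,\mu).
\end{equation}
We filter $V$ by subgroups $V_1\subset V_2\subset V_3\subset V$, as follows. A class $(z,b)$ lies
\begin{itemize}
\item in $V_3$ if $z$ is a coboundary on every cyclic subgroup of $A$;
\item in $V_2$ if $z$ is a coboundary on $A$;
\item in $V_1$ if it has a representative with $z$ of the form (\ref{lin}).
\end{itemize}

Fix representatives for all the classes in $V$, of the form (\ref{lin}) for those in $V_1$. For each $\omega\in\Alt(A)^\Gamma=E_2^{0,2}$, fix $c_\omega\in C^2(\bar E,\mu)$ such that $c_\omega|_A$ is a cocycle representing $\omega$ and $dc_\omega$ has the form (\ref{lin}). Shrink $U$ accordingly. Put $\Gamma_0=\Gamma/U=\Gal(K_0/F)$.

\subsection{Solutions and blocks}

A \emph{solution} is a lift $\bar\pi:\Omega\to\bar E$ of $\rho$, ramified outside $S$ only at $U$-split primes, together with elements $a_v\in A$ for $v\in S$ such that $\bar\pi|_{\Omega_v}=a_v\pi_va_v^{-1}$ in $\bar E$.

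A \emph{block} with values in $A$ is a cocycle $x\in Z^1(\Omega,A)$, ramified outside $S$ only at $U$-split primes, together with elements $a_v\in A$ for $v\in S$ such that $x|_{\Omega_v}=-da_v$. Blocks form a group, functorial in $A$, which acts on solutions by twisting: $\bar\pi\mapsto x\bar\pi$. They are the solutions of the split problem $A\rtimes\Gamma\to\Gamma$ with trivial local data.

For a block $x$ and $\lambda\in Z^2(\Gamma_0,A')$, put
\[
\langle x,\lambda\rangle=I(x\cup\lambda,t),
\]
where $t_v=-a_v\cup\lambda$ for $v\in S$ and $t_\q=0$ at the $U$-split primes outside $S$. This depends only on the class of $\lambda$ in $H^2(\Gamma_0,A')$. Call a block \emph{induced} if it is the image of a block with values in a free $\Fp[\Gamma_0]$-module. The dual of a free module has no $H^2$, so induced blocks pair to zero with every $\lambda$.

\begin{lemma}\label{dual}
(a) A solution exists.

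(b) Every character of $H^2(\Gamma_0,A')$ is of the form $\langle x,\cdot\rangle$ for a block $x$.
\end{lemma}

Proof. Let $\Omega_S$ be the Galois group of the maximal extension of $F$ unramified outside $S$. Let $H^i_c(\Omega_S,A)$ be the cohomology of cocycles with local trivializations at $S$, with Tate's modification at infinity. Poitou--Tate duality [Ne, Ch.~5] says that the cup product followed by $I$ makes the finite groups $H^i_c(\Omega_S,A)$ and $H^{3-i}(\Omega_S,A')$ dual to each other.

(a) The cocycle $-\rho^*\varepsilon$, with the trivializations $\xi\circ\pi_v$, defines a class $o\in H^2_c(\Omega_S,A)$. Let $Q$ be a finite set of $U$-split primes outside $S$. Adjoining homomorphisms $y_\q:\Omega_\q\to A$ for $\q\in Q$ gives a class in $H^2_c(\Omega_{S\cup Q},A)$. If that class vanishes, there is a solution with these restrictions at $Q$. Suppose that
\begin{equation}\label{pt}
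\langle o,\nu\rangle+\sum\nolimits_{\q\in Q}\inv_\q(y_\q\cup\nu)=0\qquad\hbox{for all }\nu\in H^1(\Omega_S,A').
\end{equation}
By local duality we can then change the $y_\q$ by unramified homomorphisms so that the new class pairs to zero with all of $H^1(\Omega_{S\cup Q},A')$. It therefore vanishes.

By Chebotarev's theorem, the characters $f\mapsto\inv_\q(y_\q\cup f)$ generate the dual of any finite group of $\Gamma_0$-equivariant homomorphisms $f:\Omega_{K_0}\to A'$ unramified outside $S$. So we can achieve (\ref{pt}) provided $o$ kills $H^1(\Gamma_0,A')$. On this subgroup $\langle o,\nu\rangle=\ob(-\varepsilon\cup\nu,\xi\cup\nu)$, which is zero by hypothesis.

(b) Given $\lambda\ne0$ in $H^2(\Gamma_0,A')$, we must find $x$ with $\langle x,\lambda\rangle\ne0$. If $\lambda$ remains non-zero in $H^2(\Omega_S,A')$, duality provides $x$. Otherwise $\lambda=d\nu_0$ on $\Omega_S$. The restriction of $\nu_0$ to $\Omega_{K_0}$ is an equivariant homomorphism. It is not the restriction of a cocycle $\nu$, since then $\nu_0-\nu$ would be a cochain on $\Gamma_0$ with coboundary $\lambda$.

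We can therefore choose $Q$ and $(y_\q)$ so that (\ref{pt}) holds with $o=0$, while $\sum\inv_\q(y_\q\cup\nu_0)\ne0$. As in (a), we get a block $x$, unramified outside $S\cup Q$, which agrees with $y_\q$ on inertia. Compute $\langle x,\lambda\rangle$ using $e=-x\cup\nu_0$. The term at $v\in S$ is the coboundary $-d(a_v\cup\nu_0)$, so $\langle x,\lambda\rangle=\sum\inv_\q(y_\q\cup\nu_0)\ne0$.\ \ $\square$

\subsection{The linear obstruction}

Let $\mathcal L$ be the group of pairs $(z,b)$, with $b$ a cochain on $E$ and $db=z$, such that $z$ has the form (\ref{lin}) and $\lambda,z_0,b$ factor through the quotient by $U$, with $z_0$ and $b$ taking values in $\mu^U$. Given a solution and $v\in S$, let $\pi'_v$ be the conjugate of $\pi_v$ by a lift of $a_v$ to $N$. Put
\[
\ell(z,b)=I(\bar\pi^*z,t),
\]
where $t_v=\pi_v'^*b$ for $v\in S$ and $t_\q=0$ at the $U$-split primes outside $S$. This makes sense because $z$ vanishes on $A$.

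\begin{lemma}\label{linear}
Twisting by a block $x$ adds $\langle x,\lambda\rangle$ to $\ell(z,b)$. There is a solution with $\ell=0$.
\end{lemma}

Proof. We have $(x\bar\pi)^*z=\bar\pi^*z+x\cup\lambda$ and $\hh_az=-a\cup\lambda$. So the first assertion follows from (\ref{homot}). By Lemma \ref{dual}, the second follows once we show that $\ell(z,b)$ depends only on the class of $\lambda$ in $H^2(\Gamma_0,A')$.

Suppose that $\lambda=d\nu$, and put $f=\xi\cup\nu$. Taking $e=\bar\pi^*f$, we see that $\ell(df,f)=0$. The pair
\[
(z,b)+(df,f)=(z_0-\varepsilon\cup\nu,\ b+f)
\]
defines an element of $V(E/\Gamma)$. On it $\ell$ agrees with the obstruction of the original local data, which is zero.\ \ $\square$
\medskip

At a ramified prime $\q\notin S$, write a solution as $a_\q\phi_1+u_\q\phi_2$ with $a_\q,u_\q\in A$. Call the solution \emph{balanced} if $\sum_\q\omega(a_\q,u_\q)=0$ for all $\omega\in\Alt(A)^\Gamma$. Taking $e=\bar\pi^*c_\omega$ and using (\ref{loc}), we find that this sum is $-\ell(dc_\omega,c_\omega)$. So a solution with $\ell=0$ is balanced, and so are its twists by induced blocks.

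For later use, note that when $p$ is odd every block $x$ is balanced as a solution of the split problem. This is the reciprocity law for the class $\omega(x\cup x)$.

\subsection{Cyclic decomposition groups}\label{3.4}

\begin{prop}\label{cyc}
Suppose that a solution and all its twists by induced blocks are balanced. Then one of these twists is cyclic at all its ramified primes outside $S$, and has every subgroup of order $p$ in $A$ as the image of inertia at such a prime.
\end{prop}

Proof. Put $A(-1)=\Hom(\mu_p,A)$. By Kummer theory, the $A$-component of $\bar\pi|_{\Omega_{K_0}}$ is a $\Gamma_0$-invariant element $\varkappa\in K_0^\times\otimes A(-1)$. Let $\alpha\in A(-1)$. Let $y\in K_0^\times$ be a local $p$-th power above $S$, with valuation prime to $p$ only above $U$-split primes. Shapiro's lemma gives an induced block ${\rm cor}(y\otimes\alpha)$, and twisting by it adds $\sum_\sigma\sigma y\otimes\sigma\alpha$ to $\varkappa$. At a prime $\PP\nmid p$ we identify the unramified classes in $K_{0,\PP}^\times/p$ with $\mu_p$, by the power residue symbol $(y/\PP)$.

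We use the following fact.
\smallskip

$(*)$ \emph{Let $K_1/K_0$ be a finite elementary abelian $p$-extension. Let $\Sigma$ be a finite set of places of $K_0$ containing those above $S$ and those ramified in $K_1$. Let $c_w\in K_{0,w}^\times/p$, for $w\in\Sigma$, be orthogonal to the Kummer group of $K_1$ under the sum of the Hilbert symbols. Then there are infinitely many primes $\PP$ of degree one, split in $K_1$, for which some $y\in K_0^\times$ has class $c_w$ at each $w\in\Sigma$ and has divisor $\PP$ modulo $p$ outside $\Sigma$.}
\smallskip

Indeed, let $K_2$ be the maximal elementary abelian $p$-extension of $K_0$ unramified outside $\Sigma$. The Artin symbol of $(c_w)$ in $K_2$ is trivial on $K_1$. Take $\PP$ with the inverse Frobenius element, and apply class field theory.
\smallskip

{\sl Step 1.} For each non-zero $\alpha\in A(-1)$, twist by ${\rm cor}(y\otimes\alpha)$, where $y$ is given by $(*)$ with $c_w=0$ and a new prime $\PP$. Let $Q$ be the set of ramified primes outside $S$ after these twists. Every non-zero element of $A(-1)$ is now the valuation $v_\PP(\varkappa)$ at some $\PP$ above $Q$. The later twists will be unramified at $Q$, so this property persists.
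\smallskip

{\sl Step 2.} For $\q\in Q$ choose $\PP_\q$ above $\q$. Write $\varkappa$ at $\PP_\q$ as $\varpi\otimes\alpha_\q$, with $\varpi$ a uniformizer, plus an unramified class $u_\q\in A$. We look for elements $c_\PP\in A$, for all $\PP$ above $Q$, such that
\begin{equation}\label{two}
u_\q+\sum_\sigma\sigma\, c_{\sigma^{-1}\PP_\q}\in{\rm Im}(\alpha_\q)\quad(\q\in Q),\qquad \sum_\PP v_\PP(\varkappa)\otimes c_\PP=0 .
\end{equation}
Start with $c_{\PP_\q}=-u_\q$ and the other $c_\PP$ zero. Two operations preserve the first condition. We may add to $c_\PP$ an element of the image of $\alpha=v_\PP(\varkappa)$. We may also subtract $u\in A$ from $c_\PP$ and add $\sigma u$ to $c_{\sigma\PP}$. These operations change the second sum by $\alpha\otimes\alpha(\zeta)$ and by $(\sigma-1)(\alpha\otimes u)$ respectively. By Step 1, such elements generate the kernel of
\[
A(-1)\otimes A\to\big((\Lambda^2A)(-1)\big)_{\Gamma_0}.
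\]
Since the solution is balanced, $\sum\alpha_\q\otimes u_\q$ lies in this kernel. So (\ref{two}) can be solved.

Write $c_\PP=\sum_i\alpha_i(c_{\PP,i})$, where $(\alpha_i)$ is a basis of $A(-1)$ and $c_{\PP,i}\in\mu_p$.
\smallskip

{\sl Step 3.} We construct in turn elements $y^{(i)}\in K_0^\times$ with the following properties. By the primes of $y^{(i)}$ we mean those at which its valuation is prime to $p$.

(1) The class of $y^{(i)}$ is trivial above $S$, is the unramified class $c_{\PP,i}$ at each $\PP$ above $Q$, and is trivial at all conjugates of the primes of $y^{(j)}$ for $j<i$.

(2) The primes of $y^{(i)}$ lie above distinct new $U$-split primes. They split in the field $K_1$ generated by the $p$-th roots of the components of $\varkappa$ and of the $\sigma y^{(j)}$, $j<i$.

(3) If $\PP$ is a prime of $y^{(i)}$ and $\sigma\ne1$, then $y^{(i)}$ is trivial at $\sigma\PP$.

Granting this, twist by $\sum_i{\rm cor}(y^{(i)}\otimes\alpha_i)$. The result is cyclic at $Q$ by the first condition in (\ref{two}). At a prime of $y^{(i)}$ its local class is $y^{(i)}\otimes\alpha_i$, which is cyclic. This proves the proposition.

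It remains to construct $y^{(i)}$. The local classes in (1) are orthogonal to the Kummer group of $K_1$: for $\varkappa$ this is the second condition in (\ref{two}), and the $\sigma y^{(j)}$ are unramified above $Q$. By $(*)$ there is a sequence $y_1,y_2,\dots$ of elements satisfying (1) and (2), where $y_m$ has a single prime $\PP_m$, and the $\PP_m$ lie above distinct primes of $F$. In choosing $y_m$ we may also prescribe any unramified classes at the conjugates of $\PP_k$ for $k<m$, since $K_1$ is unramified there.

For $\sigma\ne1$ put $\ell_{mk}(\sigma)=(y_m/\sigma\PP_k)$. For a function $f:\Gamma_0\setminus\{1\}\to\mu_p$ put $f^t(\sigma)=\sigma f(\sigma^{-1})$. Hilbert reciprocity for $y_m$ and $\sigma y_k$ gives $\ell_{mk}=\ell_{km}^t$.

We claim that each $s=\ell_{mm}$ can be written as $f_s+f_s^t$. For odd $p$ take $f_s=s/2$. For $p=2$ it suffices to show that $s(\sigma)=0$ for each involution $\sigma$. Consider the Evens norm of the class of $y_m$, which lies in $H^2(K_0^\sigma,\Z/2)$. It is locally trivial above $S$, because $y_m$ is. It is unramified at all other places except the one below $\PP_m$. That place splits in $K_0$, and the invariant there is the Hilbert symbol $(y_m,\sigma y_m)_{\PP_m}=s(\sigma)$. So $s(\sigma)=0$ by reciprocity.

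Now choose the $y_m$ by the following rule, applied for every $s$. If exactly one earlier index $a$ has $\ell_{aa}=s$, require $\ell_{ma}=f_s$. If exactly two earlier indices $a<b$ do, require $\ell_{ma}=-f_s^t$ and $\ell_{mb}=f_s$. There are only finitely many $s$, so we reach indices $a<b<c$ with the same $s$. Put $y^{(i)}=y_ay_b^{-1}y_c$. It satisfies (1) and (2). Writing $f=f_s$, its symbols at the non-trivial conjugates of $\PP_a$, $\PP_b$ and $\PP_c$ are
\[
s-f-f^t,\qquad f^t-s+f,\qquad -f-f^t+s .
\]
All three vanish, which is (3).\ \ $\square$

\begin{cor}\label{V1}
There is a configuration whose obstruction vanishes on $V_1$. In particular, Theorem \ref{tE} holds when $N$ is an elementary abelian $p$-group.
\end{cor}

Proof. By Lemma \ref{linear} and Proposition \ref{cyc} there is a solution with $\ell=0$ and with the properties stated in that proposition. At a ramified prime $\q\notin S$ it has the form $\bar g^{\phi}$, with $\bar g\in A$ and $\phi:\Omega_\q\to\Z/p$. Lift $\bar g$ to $g\in N$ and $\phi$ to $\tilde\phi:\Omega_\q\to\Z/n$, and put $\pi'_\q=g^{\tilde\phi}$. At the other primes outside $S$ take unramified lifts.

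For a class $(z,b)$ in $V_1$, the obstruction is $\ell(z,b)+\sum_\q\inv_\q\,\pi_\q'^*b$. Since $b|_N$ is a cocycle, this vanishes by (\ref{loc}).\ \ $\square$

\section{The higher obstructions}\label{s4}

\subsection{The effect of twisting}

We now use blocks relative to another admissible quotient $\rho_\Delta:\Omega\to\Delta$, a set $S'\supset S$ containing the places ramified in $\Delta$, and a level $U'\subset\Delta$. The results of \S\ref{s3} apply to the split problems $P\rtimes\Delta\to\Delta$, for finite $\Fp[\Delta]$-modules $P$. Call a block \emph{cyclic} if it is cyclic at all its ramified primes outside $S'$.

Let $x$ be a block with values in $P$, and put $\tilde x=(x,\rho_\Delta):\Omega\to P\rtimes\Delta$. Let $\delta\in Z^3(P\rtimes\Delta,\mu)$ vanish on $\Delta$. We define
\[
\Phi(\delta,x)=I(\tilde x^*\delta,t),
\]
where $t_v=\rho_\Delta^*\hh_{a_v}\delta$ for $v\in S'$, and $t_\q=x^*\theta$ at the ramified primes outside $S'$. Here $\theta$ is chosen in one of two ways.
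\begin{itemize}
\item[(A)] The block $x$ is cyclic, $\delta$ is a coboundary on every cyclic subgroup of $P$, and $\theta$ is any cochain on $x(\Omega_\q)$ with $d\theta=\delta$.
\item[(B)] The block $x$ is arbitrary, and $\theta$ is a fixed cochain on $P$ with $d\theta=\delta|_P$.
\end{itemize}
By (\ref{loc}), the choice of $\theta$ does not matter in case (A), and the two definitions agree when both apply. The symbol $\Phi$ is additive in $(\delta,\theta)$ and functorial in $P$. We have $\Phi(\xi\cup\lambda,x)=\langle x,\lambda\rangle$, with $\theta=0$. If $\delta=d\eta$ with $\eta|_\Delta=0$, then (\ref{homot}) shows that the terms at $S'$ vanish, so that
\begin{equation}\label{cob}
\Phi(d\eta,x)=\sum\nolimits_{\q\notin S'}\inv_\q\,x^*(\theta-\eta).
\end{equation}
In case (A) this is zero, so $\Phi(\delta,x)$ then depends only on the class of $\delta$.

Suppose that a configuration has $\bar\pi=m_0\circ\rho_\Delta$, for a homomorphism $m_0:\Delta\to\bar E$ with $m_0(U')\subset U$. Suppose that $S'$ contains all the places where its local data ramify. A cyclic block $x$ with values in $A$ gives a \emph{twisted configuration}. Its global lift is $x\bar\pi$. At $v\in S'$ we conjugate $\pi'_v$ by a lift of $a_v$. At the new ramified primes we take cyclic lifts, as in Corollary \ref{V1}.

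Define $m,m_1:A\rtimes\Delta\to\bar E$ by $m(a,g)=a\,m_0(g)$ and $m_1(a,g)=m_0(g)$. For $\beta=(z,b)$ put $\delta_\beta=m^*z-m_1^*z$.

\begin{lemma}\label{var}
For $\beta\in V_3$, twisting by $x$ adds $\Phi(\delta_\beta,x)$ to $\ob(\beta)$.
\end{lemma}

Proof. The global cocycle changes by $\tilde x^*\delta_\beta$. By (\ref{homot}), the trivialization at $v\in S'$ changes, up to a coboundary, by $\bar\pi^*\hh_{a_v}z=\rho_\Delta^*\hh_{a_v}\delta_\beta$. At a new prime the old trivialization may be taken to be zero. The new one is the pullback of $b$ from a cyclic subgroup of $N$. On that subgroup $b-\theta$ is a cocycle, so by (\ref{loc}) we may replace $b$ by $\theta$.\ \ $\square$

\subsection{The quadratic obstruction}

Take $\Delta=\bar E$, $\rho_\Delta=\bar\pi$ and $m_0={\rm id}$. For $\beta\in V_2$ fix $\theta\in C^2(A,\mu)$ with $d\theta=z|_A$.

As in the construction of the Hochschild--Serre spectral sequence, the pair $(\delta_\beta,\theta)$ determines a $1$-cocycle $\gamma_\beta:\Delta\to H^2(A,\mu)=\Alt(A)$. The construction is additive and functorial. It gives zero for a pair $(d\eta,\eta|_A)$, and it gives the coboundary of the class of $c$, up to sign, for a pair $(0,c)$. The class of $\gamma_\beta$ is inflated from the invariant of $z$ in $H^1(\Gamma,\Alt(A))$. Inflation is injective on $H^1$, so this class is non-zero when $\beta\notin V_1$.

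Choose a torsion free procyclic open normal subgroup $U_0\subset U$ of $\Delta$ such that all the $\gamma_\beta$ factor through $\Delta_0=\Delta/U_0$. Choose a finitely generated free $\Fp[\Delta_0]$-module $P$ with a surjection $P\to A$, written $u\mapsto\bar u$. All further levels will lie in $U_0$. For a block $y$ with values in $P$, put $\Phi_\beta(y)=\Phi(\delta_\beta,\bar y)$, defined as in case (B).

\begin{lemma}\label{quad}
Let $\beta\in V_2\setminus V_1$.

(a) There is a bilinear form $B:P\times P\to\mu_p$ such that, for all blocks $y,y'$,
\[
\Phi_\beta(y+y')-\Phi_\beta(y)-\Phi_\beta(y')=\sum\nolimits_{\q\notin S'}\inv_\q\,B(y\cup y').
\]

(b) There are finitely many pairs $u_k,u'_k\in P$, with $\bar u_k$ and $\bar u_k'$ linearly dependent for each $k$, such that $\sum_kB(u_k,u'_k)\ne0$, while $\sum_kB'(u_k,u'_k)=0$ for every $\Delta$-invariant bilinear form $B'$.
\end{lemma}

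Proof. Pull $(\delta_\beta,\theta)$ back to $(P\times P)\rtimes\Delta$ along the sum map, and subtract the pullbacks along the two projections. The result is a mixed pair $(\delta_{12},\theta_{12})$. By \S\ref{2.3}, the class of $\delta_{12}$ is determined by the image of $\gamma_\beta$ in $H^1(\Delta,\Hom(P\otimes P,\mu_p))$. This image is zero, because $\gamma_\beta$ comes from $\Delta_0$ and the coefficients are free over $\Fp[\Delta_0]$.

So $\delta_{12}=d\eta$ with $\eta$ mixed. The cocycle $\theta_{12}-\eta$ on $P\times P$ is mixed, so its class is that of a bilinear form $B$. Now (a) follows from (\ref{cob}).

Regard $\Alt(A)$ as a subspace of $\Hom(P\otimes P,\mu_p)$. By the properties of $\gamma_\beta$ recalled above, $\sigma B-B=\pm\gamma_\beta(\sigma)$. Since $\gamma_\beta$ is not a coboundary, $B$ is not the sum of an invariant form and an element of $\Alt(A)$. Hence some element of $P\otimes P$ is killed by $\Alt(A)$ and by all invariant forms, but not by $B$. It lies in the kernel of $P\otimes P\to\Lambda^2A$. That kernel is spanned by the tensors $u\otimes u'$ with $\bar u,\bar u'$ linearly dependent, which gives (b).\ \ $\square$

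\begin{prop}\label{V2}
There is a configuration whose obstruction vanishes on $V_2$.
\end{prop}

Proof. Start with the configuration of Corollary \ref{V1}. Let $\beta$ run over representatives of the non-zero classes in $V_2/V_1$, and take $r$ as in Lemma \ref{fourier}. Let $J$ be the set of triples $(\beta,i,\epsilon)$ with $1\le i\le r$ and $\epsilon\in\{1,2\}$.

We give local data for the split problem $P^J\rtimes\Delta\to\Delta$. For each $(\beta,i)$, and each pair $u_k,u'_k$ attached to $\beta$ by Lemma \ref{quad}(b), choose a new $U'$-split prime. At this prime put $u_k\phi_1$ in the coordinate $(\beta,i,1)$, put $u'_k\phi_2$ in the coordinate $(\beta,i,2)$, and put zero in the other coordinates. At all other places take trivial data.

A class in $H^2(P^J\rtimes\Delta,\mu)$ restricts to an invariant alternating form on $P^J$. This form pairs any two coordinates by an invariant bilinear form on $P$. So, by (\ref{loc}) and Lemma \ref{quad}(b), these data have trivial obstruction. Corollary \ref{V1} gives a block $(y_j)_{j\in J}$ with these restrictions at the chosen primes, and cyclic at its other ramified primes.

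For $s\in\Fp^J$ put $y_s=\sum s_jy_j$. The block $\bar y_s$ is cyclic, also at the chosen primes, because $\bar u_k$ and $\bar u'_k$ are dependent. Let $\Psi(s)$ be the restriction to $V_2$ of the obstruction of the configuration twisted by $\bar y_s$.

For a class in $V_1$, twisting adds $\langle\bar y_s,\lambda\rangle$. This is zero, since $\lambda$ comes from $\Delta_0$ and $P$ is free. So $\Psi$ has values in $(V_2/V_1)^*$.

By Lemmas \ref{var} and \ref{quad}(a),
\[
D_sD_{s'}\Psi(\,\cdot\,)(\beta)=\sum\nolimits_\q\inv_\q\,B(y_s\cup y_{s'}).
\]
The primes where $(y_j)$ is cyclic contribute zero. If $s$ is supported on the coordinates $(\beta,i,1)$ and $s'$ on the coordinates $(\beta,i,2)$, the sum is $\sum_kB(u_k,u'_k)\cdot\sum_is_is'_i$. By Lemma \ref{fourier}, $\Psi$ takes the value zero.\ \ $\square$

\subsection{The cubic obstruction}

\begin{prop}\label{V3}
There is a configuration whose obstruction vanishes on $V_3$.
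\end{prop}

Proof. Let $(\chi_i)$ be a basis of $\Hom(A,\Z/p)$, and write ${\rm Bock}$ for the Bockstein. By the K\"unneth formula, $H^3(A,\mu)$ has a basis consisting of the classes $\chi_i\cup{\rm Bock}\,\chi_j$ for $i\le j$ and $\chi_i\cup\chi_j\cup\chi_k$ for $i<j<k$.

If $p=2$, their restrictions to $\langle a\rangle$ are given by the functions $\chi_i(a)\chi_j(a)$ and $\chi_i(a)\chi_j(a)\chi_k(a)$. These functions are linearly independent, so $V_3=V_2$ and there is nothing to prove.

Let $p$ be odd. Restriction to cyclic subgroups now detects exactly the classes of the first kind. So for $\beta\in V_3\setminus V_2$, the class of $z|_A$ is a non-zero combination of triple products. Consider the mixed cocycle on $A^3\rtimes\bar E$ which is the alternating sum of the pullbacks of $z$ along the eight maps $(a_1,a_2,a_3,g)\mapsto(\prod_{i\in Y}a_i)\,g$, for $Y\subset\{1,2,3\}$. By \S\ref{2.3} it is cohomologous to
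\begin{equation}\label{triple}
\tau_\beta(\xi_1\cup\xi_2\cup\xi_3)
\end{equation}
for an invariant trilinear form $\tau_\beta$ on $A$, and $\tau_\beta\ne0$.

Next we observe that, for $\beta\in V_2$, the cocycle $\delta_\beta$ becomes a coboundary on $P\rtimes\Delta$. Its restriction to $P$ is a coboundary. Its invariant in $H^1(\Delta,\Alt(P))$ comes from $\Delta_0$, and so vanishes, because $\Alt(P)$ is a direct summand of the free module $\Hom(P\otimes P,\mu_p)$. Finally $H^2(\Delta,P')=0$ by Shapiro's lemma, since $U_0$ has cohomological dimension one.

Start with the configuration of Proposition \ref{V2}, and enlarge $S'$ accordingly. Let $\beta$ run over representatives of the non-zero classes in $V_3/V_2$, and define $r$ and $J$ as before. Proposition \ref{cyc}, applied to the zero block, gives a cyclic block $(y_j)_{j\in J}$ with values in $P^J$ for which
\[
\rho'=((y_j),\bar\pi):\Omega\to\Delta'=P^J\rtimes\Delta
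\]
is surjective. For $s\in\Fp^J$, twist the configuration by $\bar y_s$. The new global lift is $m_s\circ\rho'$, where $m_s((u_j),g)=(\sum s_j\bar u_j)\,g$.

We now twist a second time, using blocks relative to $\Delta'$, with the ramified primes of $(y_j)$ added to $S'$. Let $\delta_{\beta,s}$ be the cocycle of Lemma \ref{var} for $m_0=m_s$, pulled back to $P\rtimes\Delta'$. It is the difference of two pullbacks of $\delta_\beta$ from $P\rtimes\Delta$. By the observation above, neither twist changes the obstruction on $V_2$, provided the second block is the image of a cyclic block with values in $P$.

For $\beta\in V_3$, the second difference $D_{s_1}D_{s_2}\delta_{\beta,s}$ with respect to $s$ is a pullback of the mixed cocycle considered above. By (\ref{triple}) it is cohomologous to $\xi\cup\lambda^\beta_{s_1,s_2}$. Here $\lambda^\beta_{s_1,s_2}\in Z^2(\Delta',P')$ is the cup product, formed with $\tau_\beta$, of the two cocycles $\sum s_{1j}\bar\xi_j$ and $\sum s_{2j}\bar\xi_j$. It is independent of $s$ and bilinear in $s_1,s_2$.

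Let $\lambda^\beta_{ik}$ be its value on the basis vectors $(\beta,i,1)$ and $(\beta,k,2)$. For fixed $\beta$, these $r^2$ classes are linearly independent. Indeed, their restrictions to $P^J$ have non-zero commutator forms, supported on different pairs of coordinates.

Choose a level in $\Delta'$, and let $J'$ be the set of pairs $(\beta,l)$ with $1\le l\le r$. By Lemma \ref{dual}(b) there is a block $(y'_j)_{j\in J'}$ with values in $P^{J'}$ such that $\langle y'_{\beta,l},\lambda^\beta_{ik}\rangle$ is $1/p$ when $i=k=l$ and is zero otherwise. Since $p$ is odd, all blocks are balanced. By Proposition \ref{cyc} we can make this block cyclic by adding an induced block, which does not change the pairings.

For $(s,s')\in\Fp^J\times\Fp^{J'}$, let $\Psi(s,s')\in(V_3/V_2)^*$ be the obstruction after twisting by $\bar y_s$ and then by $\bar y'_{s'}$. By Lemma \ref{var},
\[
\Psi(s,s')(\beta)=\Psi(s,0)(\beta)+\Phi(\delta_{\beta,s},y'_{s'}).
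\]
Take two differences in $s$ and one in $s'$. The result is $\langle y'_{s_3},\lambda^\beta_{s_1,s_2}\rangle$. On the coordinates belonging to $\beta$, this equals $p^{-1}\sum_is_{1i}s_{2i}s_{3i}$. By Lemma \ref{fourier}, $\Psi$ takes the value zero.\ \ $\square$

\subsection{Proof of Proposition \ref{step}}

Start with the configuration of Proposition \ref{V3}. We keep $\bar\pi$ and change only the local lifts.

Let $C\subset A$ have order $p$. At some prime $\q\notin S$ we have $\pi'_\q=g^{\tilde\phi}$, where $g\in N$ maps to a generator of $C$ and the reduction $\phi$ of $\tilde\phi$ modulo $p$ is ramified. Replace $\tilde\phi$ by $\tilde\phi+kp\,\phi_2$, with $k\in\Z$. The result is again a configuration.

Let $(z,b)\in V$. On $C$ write $z=\zeta\,\chi\cup{\rm Bock}\,\chi+df$, where $\chi:C\to\Z/p$ sends the image of $g$ to $1$ and $\zeta\in\mu_p$. Let $u:\Z/n\to\Z/p$ be the function $i\mapsto\lfloor i/p\rfloor$. Then $d(\chi\cup u)=\chi\cup{\rm Bock}\,\chi$ on $\Z/n$. Since $H^2(\Z/n,\mu)=0$, the pullback of $b$ to $\Z/n$ equals $\zeta\,\chi\cup u+f$ up to a coboundary. Our replacement adds $k\phi_2$ to $u\circ\tilde\phi$. So it adds
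\[
k\cdot\inv_\q(\zeta\,\phi\cup\phi_2)
\]
to $\ob(z,b)$. For $k=1$ this is a character of $V$ whose kernel consists exactly of the classes with $z|_C$ a coboundary. As $C$ varies, these characters generate $(V/V_3)^*$. We can therefore make the obstruction vanish. This proves Proposition \ref{step}, and with it Theorem \ref{tE}.\ \ $\square$

\section{Determinants of resolvents and realizable classes}\label{s5}

\subsection{The class group}

Let $G$ be any finite group, and take $\mu$ to involve the primes dividing $|G|$. Let $\T$ be the torus over $F$ whose character group is the group $R_G$ of virtual $F^c$-valued characters of $G$. For an $F$-algebra $k$ we have $\Det:k[G]^\times\to\T(k)$. The group $\Det(G)$ is a constant subgroup of $\T$, isomorphic to $G^\ab$. The quotient $\T'=\T/\Det(G)$ is the torus whose characters are the $\chi\in R_G$ with $\det\chi=1$.

Let $\Ad$ be the adele ring of $F$. Put $\mathcal U=\prod_v\Det(\O_v[G]^\times)$, with $\O_v=F_v$ for infinite $v$. Fr\"ohlich's description [F, Ch.~I, \S 2] reads
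\[
\Cl(\O_F[G])=\T(\Ad)/\T(F)\,\mathcal U .
\]
We define $\CC$ to be the quotient of $\T'(\Ad)$ by $\T'(F)$ and the image of $\mathcal U$.

\begin{lemma}
The group $\CC$ is profinite, and $\Cl(\O_F[G])\to\CC$ is injective.
\end{lemma}

Proof. An isogeny of tori induces a proper map of idele class groups. So the image of the open subgroup $\mathcal U$ in $\T'(\Ad)/\T'(F)$ is closed. It contains the image of $\T'(F\otimes{\bf R})^0$, and so the quotient is profinite.

Suppose that $t\in\T'(F)$ lifts to $\T(\Ad)$. Its coboundary in $\Hom(\Omega,G^\ab)$ is locally trivial, hence trivial, so $t$ lifts to $\T(F)$. The kernel $\prod_v\Det(G)$ of $\T(\Ad)\to\T'(\Ad)$ lies in $\mathcal U$. Injectivity follows.\ \ $\square$
\medskip

Galois $G$-algebras correspond to homomorphisms $\pi:\Omega\to G$. Taking resolvends identifies the algebra with
\[
\{x\in F^c[G]:\ \omega(x)=x\,\pi(\omega)\hbox{ for all }\omega\in\Omega\},
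\]
and its ring of integers $\O_\pi$ with the elements having integral coefficients. The same holds locally.

If $\pi_v$ is tame, let $r$ be a generator of $\O_{\pi_v}$ over $\O_v[G]$. The image of $\Det(r)$ in $\T'$ is a point ${\rm r}(\pi_v)\in\T'(F_v)$, well defined modulo $\Det(\O_v[G]^\times)$. Its coboundary in $\Hom(\Omega_v,G^\ab)$ is $\pi_v^\ab$. For a tame global $\pi$, the class $[\O_\pi]$ is represented by the quotient of the determinants of local generators by that of a global generator of the algebra [F, Ch.~I, \S 4]. The latter has image in $\T'(F)$. Hence
\begin{equation}\label{class}
[\O_\pi]=({\rm r}(\pi_v))_v\qquad\hbox{in }\CC .
\end{equation}

\subsection{Local resolvents}

Let $v$ be finite, with residue field $k$. For $g\in G$ let $u_v(g)={\rm r}(\pi_v)$, where $\pi_v$ is unramified with Frobenius $g$.

\begin{lemma}
The map $u_v:G\to\T'(F_v)/\Det(\O_v[G]^\times)$ is a homomorphism.
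\end{lemma}

Proof. Let $k'/k$ have degree $|G|$. By Hilbert's Theorem 90 there are units $r_g\in W(k')[G]^\times$ with ${\rm Frob}(r_g)=r_g\,g$, and $r_g$ generates $\O_{\pi_v}$. The determinant of $r_gr_{g'}r_{gg'}^{-1}$ is fixed by Frobenius. Taylor's fixed point theorem, in the form of [CPT1, Theorems 1.2 and 1.5], states that
\[
\Det(W(k')[G]^\times)^{\Gal(k'/k)}=\Det(W(k)[G]^\times).
\]
So this determinant lies in $\Det(\O_v[G]^\times)$.\ \ $\square$
\medskip

Let $\iota$ run over the injective homomorphisms $\mu_e\to G$, for $e>1$. Put
\[
\mathcal N_\iota=\{(g,\omega)\in G\times\Omega:\ g\,\iota(\zeta)g^{-1}=\iota(\omega\zeta)\hbox{ for all }\zeta\}.
\]
Let $F_\iota$ be the fixed field of the image of $\mathcal N_\iota$ in $\Omega$. If $\chi\circ\iota$ contains the character $\zeta\mapsto\zeta^j$ with multiplicity $m_j$, put
\[
\langle\chi,\iota\rangle=\sum\nolimits_{0\le j<e}j\,m_j/e .
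\]
This is McCulloh's Stickelberger pairing. It is an integer when $\det\chi=1$, so it defines a cocharacter of $\T'$ over $F_\iota$. Composing with the norm gives $\Theta_\iota:\Ad_{F_\iota}^\times/F_\iota^\times\to\CC$. We set
\[
\JJ=\prod_{v\nmid\infty}G^\ab\times\prod_\iota\Ad_{F_\iota}^\times,\qquad \Theta=\prod_vu_v\cdot\prod_\iota\Theta_\iota:\JJ\to\CC .
\]

Let $\pi_v$ be tame and ramified, with inertia group of order $e$. Let $\varpi$ be a uniformizer, or $-1$ if $v$ is real, and put $\kappa(\omega)=\omega(\varpi^{1/e})/\varpi^{1/e}$. Then
\begin{equation}\label{dec}
\pi_v=(\iota\circ\kappa)\cdot\pi_v^0
\end{equation}
for a unique $\iota$ and an unramified homomorphism $\pi_v^0$, trivial if $v$ is real, with $(\pi^0_v(\omega),\omega)\in\mathcal N_\iota$. In particular, $\Omega_v$ singles out a place of $F_\iota$ with completion $F_v$. We regard $\varpi$ as an idele of $F_\iota$ at this place.

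Put $e_j=e^{-1}\sum_\zeta\zeta^{-j}\iota(\zeta)$ and $s=\sum_{0\le j<e}\varpi^{j/e}e_j$. One checks that $\omega(s)=\pi_v^0(\omega)^{-1}s\,\pi_v(\omega)$. If $r^0$ generates $\O_{\pi_v^0}$, then $r^0s$ generates $\O_{\pi_v}$. For finite $v$ this is seen over the maximal unramified extension, where the $e_j$-component of an element of $\O_{\pi_v}$ is an integral multiple of $\varpi^{j/e}$. Since $\Det(s)(\chi)=\varpi^{\langle\chi,\iota\rangle}$, we recover the familiar decomposition (compare [Mc], [AM])
\begin{equation}\label{stick}
{\rm r}(\pi_v)={\rm r}(\pi_v^0)\,\Theta_\iota(\varpi).
\end{equation}

\subsection{Residues}

Let $\beta\in\BB$, regarded as a class in $H^2(G\times\Omega,\mu)$. Pull it back along
\[
\mu_e\rtimes\mathcal N_\iota\to G\times\Omega,\qquad(\zeta,g,\omega)\mapsto(\iota(\zeta)g,\omega).
\]
Since $H^2(\mu_e,\mu)=0$, the pullback is the sum of a class on $\mathcal N_\iota$ and a class $\xi\cup\psi$, with $\psi\in\Hom(\mathcal N_\iota,\Z/e)$. On the centralizer of $\iota$ in $G$, the character $\psi$ is the commutator pairing of $\beta$ with $\iota$, which is trivial. So $\psi$ is a character $\psi_{\iota,\beta}$ of $\Gal(F^c/F_\iota)$.

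We define $\partial:\JJ\to\BB^*$ to be zero on the factors $G^\ab$, and on $f\in\Ad_{F_\iota}^\times$ we put
\[
\partial f(\beta)=\sum\nolimits_w\inv_w\big((f_w)\cup\psi_{\iota,\beta}\big),
\]
where $(f_w)$ is the Kummer class. This is continuous and trivial on $F_\iota^\times$. An unramified homomorphism pulls $\beta$ back to zero, since $\beta$ has coefficients in $\mu_F$. So (\ref{dec}) gives
\begin{equation}\label{res}
\inv_v\,\pi_v^*\beta=\partial\varpi(\beta).
\end{equation}

We also need the classes $\xi\cup\nu\in H^2(G\times\Omega,\mu)$, where $\xi$ is the projection to $G^\ab$ and $\nu\in H^1(\Omega,\Hom(G,\mu))$. We call these \emph{algebraic}. They are the classes which vanish on both $G$ and $\Omega$. For $t\in\T'(\Ad)$ let $\hat\nu(t)$ be the sum of the local invariants of the cup products of the coboundaries of the $t_v$ with $\nu$. Then $\hat\nu$ is a continuous character of $\CC$ which vanishes on $\Cl(\O_F[G])$.

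By (\ref{dec}), a family $(\pi_v)$ of tame local homomorphisms, almost all unramified, determines an element $j\in\JJ$. Its components are the Frobenius elements of the $\pi_v^0$ and the ideles $\varpi$. By (\ref{stick}) and (\ref{res}),
\begin{equation}\label{sum}
\begin{gathered}
({\rm r}(\pi_v))_v=\Theta(j),\qquad \sum\nolimits_v\inv_v\,\pi_v^*\beta=\partial j(\beta),\\
\sum\nolimits_v\inv_v\,\pi_v^*(\xi\cup\nu)=\hat\nu(\Theta(j)).
\end{gathered}
\end{equation}

\begin{lemma}\label{approx}
Let $j\in\JJ$, let $\CC_1$ be a finite quotient of $\CC$, and let $S_0$ be a finite set of places. There is a tame family $(\pi_v)$, trivial almost everywhere and unramified at $S_0$, whose element of $\JJ$ has the same image as $j$ in $\CC_1\times\BB^*$.
\end{lemma}

Proof. Enlarge $S_0$ so that it contains the places dividing $|G|\infty$, and so that $u_v$ has trivial image in $\CC_1$ for $v\notin S_0$. At the finite places of $S_0$ take unramified homomorphisms, with Frobenius elements lifting the components of $j$.

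For each $\iota$, the map $\Ad^\times_{F_\iota}\to\CC_1\times\BB^*$ is a continuous homomorphism on the idele class group. By Chebotarev's theorem, the $\iota$-component of $j$ has the same image as a uniformizer at a prime of degree one. We can take these primes above distinct primes $v\notin S_0$. Take $\Omega_v$ to be a decomposition group of the chosen prime, so that it lies in the image of $\mathcal N_\iota$. Choose $g$ with $(g,{\rm Frob}_v)\in\mathcal N_\iota$, and define $\pi_v$ by (\ref{dec}) with $\pi_v^0({\rm Frob}_v)=g$. At all other places take $\pi_v=1$.\ \ $\square$

\subsection{Proofs of Theorems \ref{tA} and \ref{tB}}

If $\pi$ is a tame global homomorphism and $j$ is the element attached to its restrictions, then $[\O_\pi]=\Theta(j)$ by (\ref{class}) and (\ref{sum}). The reciprocity law gives $\partial j=0$. This is the inclusion in Theorem \ref{tB}(a).

Now let $G$ be solvable, and let $c=\Theta(j)$ lie in $\Cl(\O_F[G])$, with $\partial j=0$. We construct a field which realizes $c$.
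\smallskip

{\sl Step 1.} Choose a finite quotient $\CC_0$ of $\CC$ into which $\Cl(\O_F[G])$ injects. Let $K$ be a finite Galois extension which splits $\T'$. The norm gives a continuous homomorphism $\T'(\Ad_K)/\T'(K)\to\CC_0$, which by class field theory cuts out a finite abelian extension of $K$. Let $K_0/F$ be a finite Galois extension containing this field and the extension given in Theorem \ref{tA}. If a prime $v$ splits completely in $K_0$, then all of $\T'(F_v)$ has trivial image in $\CC_0$.

Put $\Gamma=\Gal(K_0(\mu)/F)$ and $E=G\times\Gamma$. Take a level $U$ which fixes $K_0$.
\smallskip

{\sl Step 2.} Let $V'\subset V(E/\Gamma)$ consist of the classes $\beta$ with $[g,g']_\beta=0$ for all commuting $g,g'\in G$. The restriction of such a class to $H^2(G,\mu)=\Hom(H_2(G,\Z),\mu)$ is $\Gamma$-invariant, so it has values in $\mu_F$. By the universal coefficient theorem it comes from $\BB$. Hence $V'$ is generated by the image of $\BB$ and by finitely many algebraic classes $\xi\cup\nu$.

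Choose a finite quotient $\CC_1$ of $\CC$ through which $\CC_0$ and these characters $\hat\nu$ factor. Apply Lemma \ref{approx}, with $S_0$ containing the places dividing $|G|\infty$ and the places given in Theorem \ref{tA}. We obtain tame local data for $E\to\Gamma$ whose resolvents have image $c$ in $\CC_1$. By (\ref{sum}), their obstruction vanishes on $V'$, because $\partial j=0$ and $\hat\nu(c)=0$.

The characters $\beta\mapsto[g,g']_\beta$ generate $(V(E/\Gamma)/V')^*$. By (\ref{loc}), we can therefore make the whole obstruction vanish by inserting data $g^{\phi_1}g'^{\phi_2}$ at finitely many further $U$-split primes. These data are tame, and by Step 1 they do not change the image of the resolvents in $\CC_0$.
\smallskip

{\sl Step 3.} Apply Theorem \ref{tE}. Take $S$ to contain $S_0$, all the places where the data are non-trivial or $\Gamma$ is ramified, and all $v$ for which $u_v$ is non-trivial in $\CC_0$. We get a surjection $\Omega\to G\times\Gamma$. Its first component $\pi$ defines a Galois field extension $L/F$ with group $G$. This extension is tame, unramified at $S_0$ and linearly disjoint from $K_0$.

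Compute (\ref{class}) in $\CC_0$. The places in $S$ contribute $c$. The ramified primes outside $S$ split completely in $K_0$, so they contribute nothing. The unramified primes outside $S$ contribute nothing by the choice of $S$. Thus $[\O_L]=c$.
\smallskip

This proves Theorem \ref{tB}(a). Since $\Theta$ and $\partial$ are homomorphisms, it also proves Theorem \ref{tA}.

For Theorem \ref{tB}(b), let $\BB_0$ be the kernel of $\BB\to H^2(G,\mu)$, so that $\BB/\BB_0=\Hom(\overline H_2(G),\mu_F)$. A class $\beta\in\BB_0$ is algebraic, say $\beta=\xi\cup\nu$. By (\ref{sum}) and Lemma \ref{approx}, we have $\partial j(\beta)=\hat\nu(\Theta(j))$ for all $j\in\JJ$. So $\partial$ maps $\Theta^{-1}(\Cl(\O_F[G]))$ into
\[
(\BB/\BB_0)^*\cong\overline H_2(G)/w_F\overline H_2(G).
\]
By part (a), $M(\O_F[G])/R(\O_F[G])$ is a quotient of the image.\ \ $\square$

\section{A counterexample to McCulloh's formula}\label{s6}

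We prove Theorem \ref{tC}. The argument does not use Theorem \ref{tE}.
\smallskip

{\sl Step 1. The group.} Let $X={\bf F}_2^4$, with basis $x_1,\dots,x_4$. Let $\widetilde G$ be the set $X\times\Lambda^2X$ with the product
\[
(a,b)(a',b')=\Big(a+a',\ b+b'+\sum_{i>j}a_ia'_j\,x_j\wedge x_i\Big).
\]
This is a group of order $2^{10}$ and exponent $4$, and the elements $\tilde g_i=(x_i,0)$ are involutions. Put
\[
\tilde g_5=(\tilde g_1\tilde g_2\tilde g_3\tilde g_4)^{-1},\qquad z=\tilde g_5^2=\Big(0,\sum_{i<j}x_i\wedge x_j\Big).
\]
Commutators in $\widetilde G$ are decomposable bivectors, while the Pfaffian of $z$ is $1+1+1\ne0$. So $z$ is not a commutator.

Let $G=\widetilde G/\langle z\rangle$. Commuting elements of $G$ have commuting lifts. The images $g_1,\dots,g_5$ of the $\tilde g_i$ are involutions with product $1$.

If $\sigma\tau\sigma^{-1}=\tau^{-1}$ in $G$, define $\epsilon(\tau)\in\{0,1\}$ by
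\[
\tilde\sigma\tilde\tau\tilde\sigma^{-1}\tilde\tau=z^{\epsilon(\tau)}.
\]
This is independent of the lifts. It is also independent of $\sigma$, which is determined up to the centralizer of $\tau$. If $\tau$ is not conjugate to its inverse, put $\epsilon(\tau)=0$. Then $\epsilon(\tau)$ depends only on the conjugacy class of the subgroup $\langle\tau\rangle$. We have $\epsilon(1)=\epsilon(g_1)=\dots=\epsilon(g_4)=0$ and $\epsilon(g_5)=1$.
\smallskip

{\sl Step 2. A reciprocity law.} Let $F$ be totally complex, and let $\pi:\Omega\to G$ be tame. It is unramified above $2$. At an odd prime $v$, let $\sigma$ be the image of Frobenius and $\tau_v$ the image of a generator of tame inertia. Then $\pi_v$ lifts to $\widetilde G$ if and only if $\tilde\sigma\tilde\tau_v\tilde\sigma^{-1}=\tilde\tau_v^{Nv}$. If $Nv\equiv1\bmod4$, this always holds. If $Nv\equiv3\bmod4$, it holds exactly when $\epsilon(\tau_v)=0$.

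Let $\chi_{-4}$ be the idele class character of $F$ which cuts out $F(\sqrt{-1})$, with values in $\Q/\Z$. The reciprocity law for the class of $\widetilde G$ gives
\begin{equation}\label{recip}
\sum\nolimits_{v\nmid2\infty}\epsilon(\tau_v)\,\chi_{-4}(v)=0 .
\end{equation}

{\sl Step 3. The field.} For a rational-valued virtual character $\chi$ we have
\[
\langle\chi,\iota\rangle=\tfrac12\big(\chi(1)-\dim\chi^{{\rm Im}(\iota)}\big).
\]
By Artin's induction theorem, the functions $C\mapsto\dim\chi^C$ span all rational functions on the conjugacy classes of cyclic subgroups. So there are such a $\chi$ and an integer $m>0$ with $\langle\chi,\iota\rangle=m\,\epsilon(\tau)$ whenever $\tau$ generates ${\rm Im}(\iota)$. These numbers are integers, so $\det\chi=1$.

Take distinct primes $\ell,\ell'\equiv1\bmod4m$, and Dirichlet characters $\eta_\ell,\eta_{\ell'}$ of order $2m$ with these conductors. They are even. Writing characters additively, let $F$ be the abelian field whose character group is generated by
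\[
\eta_\ell+\eta_{\ell'}\quad\hbox{and}\quad\chi_{-4}+m\eta_\ell .
\]
This field is totally complex and does not contain $\sqrt{-1}$. Over $F$ the character $\eta=\eta_\ell=-\eta_{\ell'}$ is everywhere unramified, and $m\eta=\chi_{-4}$.
\smallskip

{\sl Step 4. The class.} The formula $\alpha(t)=\eta(t(\chi))$ defines a character of $\CC$. Unramified resolvents are units, so $\alpha$ kills them. By (\ref{class}), (\ref{stick}) and (\ref{recip}), every tame $\pi$ satisfies
\[
\alpha([\O_\pi])=\sum\nolimits_vm\,\epsilon(\tau_v)\,\eta(v)=0 .
\]

Let $\iota_k:\mu_2\to G$ send $-1$ to $g_k$, so that $F_{\iota_k}=F$. Let $\varpi$ be a uniformizer at a prime $\q$ with $N\q\equiv3\bmod4$, and put
\[
c=\prod\nolimits_{k=1}^5\Theta_{\iota_k}(\varpi)\in\Theta(\JJ).
\]
Since $g_1\cdots g_5=1$, the function $\sum_k\langle\,\cdot\,,\iota_k\rangle$ takes integer values on all of $R_G$. So it is a cocharacter of $\T$ over $F$, and $c$ comes from $\T(\Ad)$. Thus $c\in M(\O_F[G])$. But
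\[
\alpha(c)=\sum\nolimits_k\epsilon(g_k)\,\chi_{-4}(\q)=\tfrac12 ,
\]
so $c$ is not realizable.\ \ $\square$

\begin{thebibliography}{CPT2}

\bibitem[AM]{AM} A. Agboola and L. R. McCulloh, On the relative Galois module structure of rings of integers in tame extensions, Algebra Number Theory 12 (2018).

\bibitem[BGS]{BGS} N. P. Byott, C. Greither and B. Soda\"igui, Classes r\'ealisables d'extensions non ab\'eliennes, J. reine angew. Math. 601 (2006).

\bibitem[BS]{BS} N. P. Byott and B. Soda\"igui, Realizable Galois module classes for tetrahedral extensions, Compositio Math. 141 (2005).

\bibitem[CPT1]{CPT1} T. Chinburg, G. Pappas and M. J. Taylor, ${\rm K}_1$ of a $p$-adic group ring I. The determinantal image, arXiv:0904.2563.

\bibitem[CPT2]{CPT2} T. Chinburg, G. Pappas and M. J. Taylor, ${\rm K}_1$ of a $p$-adic group ring II. The determinantal kernel $\SK_1$, arXiv:1303.5337.

\bibitem[Co]{Co} A. Cobbe, Steinitz classes of tamely ramified Galois extensions of algebraic number fields, J. Number Theory 130 (2010).

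\bibitem[D]{D} J. L. Demeio, Solvable descent and the Grunwald problem for solvable groups, preprint, 2026.

\bibitem[F]{F} A. Fr\"ohlich, Galois module structure of algebraic integers, Springer, 1983.

\bibitem[HS]{HS} G. Hochschild and J.-P. Serre, Cohomology of group extensions, Trans. Amer. Math. Soc. 74 (1953).

\bibitem[HW]{HW} Y. Harpaz and O. Wittenberg, Z\'ero-cycles sur les espaces homog\`enes et probl\`eme de Galois inverse, J. Amer. Math. Soc. 33 (2020).

\bibitem[LS]{LS} D. Loughran and T. Santens, Malle's conjecture and Brauer groups of stacks, preprint, 2024.

\bibitem[Mc]{Mc} L. R. McCulloh, Galois module structure of abelian extensions, J. reine angew. Math. 375/376 (1987).

\bibitem[Ne]{Ne} J. Nekov\'a\v r, Selmer complexes, Ast\'erisque 310 (2006).

\bibitem[NSW]{NSW} J. Neukirch, A. Schmidt and K. Wingberg, Cohomology of number fields, 2nd edition, Springer, 2008.

\bibitem[O]{O} R. Oliver, Whitehead groups of finite groups, London Math. Soc. Lecture Note Series 132, 1988.

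\bibitem[Sm]{Sm} A. Smith, $2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture, preprint, 2017.

\bibitem[Ta]{Ta} J. Tate, Global class field theory, in: Algebraic number theory (J. W. S. Cassels and A. Fr\"ohlich, eds.), Academic Press, 1967.

\bibitem[T]{T} M. J. Taylor, On Fr\"ohlich's conjecture for rings of integers of tame extensions, Invent. Math. 63 (1981).

\end{thebibliography}

\end{document}
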